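# Exponential chaos, positivity and ultrametricity in all Ising mixed p-spin models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take two jointly Gaussian Ising mixed $p$-spin models, with arbitrary mixtures, temperatures, external fields and correlations. Unless the two Hamiltonians coincide up to a global spin flip, we prove that their overlap concentrates at an explicit value, with exponentially small deviation probabilities. This gives chaos in disorder, in temperature and in the external field. For a single model we prove positivity and ultrametricity of the overlap, also with exponential bounds. No evenness, convexity or genericity is assumed, and the results concern the unperturbed Gibbs measures.

## 1. Results

Fix $h\in\mathbb R^d$ and positive semidefinite $d\times d$ matrices $B_p$, $p\ge2$, with $\sum_p2^p\operatorname{tr}B_p<\infty$. For $a\le d$ and $\sigma\in\{\pm1\}^N$, let
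$$H_N^a(\sigma)=\sum_{p\ge2}N^{-(p-1)/2}\sum_{i_1,\dots,i_p}g^a_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p}+h_a\sum_i\sigma_i,$$
where the vectors $(g^a_{i_1\dots i_p})_{a\le d}$ are independent with law $N(0,B_p)$. Temperatures are absorbed in $B_p$ and $h$. With $R(\sigma,\sigma')=\sigma\cdot\sigma'/N$,
$$\operatorname{Cov}(H_N^a(\sigma),H_N^b(\sigma'))=N\xi_{ab}(R(\sigma,\sigma')),\qquad \xi_{ab}(x)=\sum_pB_{p,ab}x^p.$$
We assume only that $\xi_{aa}\not\equiv0$. Let $G_N^a=e^{H_N^a}/Z_N^a$ be the Gibbs measure, $\mu_a$ its Parisi measure, and $\eta_a=\min\operatorname{supp}\mu_a$. For a single model we drop the indices. In the three theorems, $K$ depends on the model and on $\delta$, but not on $N$.

**Theorem 1 (chaos).** Let $d=2$. Suppose there is no $\iota\in\{\pm1\}$ such that $H_N^2(\sigma)=H_N^1(\iota\sigma)$ almost surely for all $N,\sigma$. Then for every $\delta>0$,
$$\mathbb E\,G_N^1\otimes G_N^2\big(|R(\sigma^1,\sigma^2)-q^*_{12}|\ge\delta\big)\le Ke^{-N/K}.$$
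Here $q^*_{12}$ is the unique solution of (3) below. It is zero if $h_1h_2=0$.

**Theorem 2 (positivity).** Consider a single model with $h\neq0$ or with $\xi$ not even. For every $\delta>0$,
$$\mathbb E\,G_N^{\otimes2}\big(R(\sigma^1,\sigma^2)\le\eta-\delta\big)\le Ke^{-N/K}.$$

**Theorem 3 (ultrametricity).** For every single model and every $\delta>0$, with $R_{ab}=R(\sigma^a,\sigma^b)$,
$$\mathbb E\,G_N^{\otimes3}\big(|R_{12}|\le\min(|R_{13}|,|R_{23}|)-\delta\big)\le Ke^{-N/K}.$$

By Theorem 2, the absolute values can be removed unless $h=0$ and $\xi$ is even. In that case the law of the overlap is symmetric. The case excluded from Theorem 1 is that of a single system, whose overlap need not concentrate. The proofs use compactness and give no explicit value of $K$.

### Previous results

*Disorder chaos and positivity.* For even mixtures, disorder chaos is due to Chatterjee [8] and Chen [9], and positivity to Talagrand [19, Chapter 14]. Chen [11, Theorems 7–9] proved exponential bounds for some models with odd interactions. He requires convexity of the covariance functions on $[-1,1]$ and monotonicity of certain ratios of their second derivatives. His chaos theorem also requires $\xi_{11}=\xi_{22}$ and $h_1=h_2$. Eldan [12] proved disorder chaos of the ground state without evenness.

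*Temperature chaos and ultrametricity.* Panchenko proved ultrametricity under the Ghirlanda–Guerra identities [14], and temperature chaos for generic even mixtures [17], both as limit statements. Recently Aronow and Lopatto [2] identified the limiting overlap array of all even mixtures, which includes its ultrametricity. They also proved temperature chaos for the zero-field SK model and gave a criterion for other even mixtures.

*What is new.* Theorems 1 and 2 remove all the restrictions in [11] listed above. They cover, for example, the pure odd $p$-spin models. Theorem 1 gives temperature chaos for every mixture and every field, and Theorem 3 gives ultrametricity for every mixture. They also give the exponential bounds sought in Talagrand's program on coupled systems [19, §15.7], which [11] cites as open. To my knowledge, these two exponential bounds are new even for the SK model.

### Method

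If an overlap constraint has no exponential cost, the constrained system inherits every exponentially likely property of the individual systems. We use one such property: the empirical law of the local fields is log-concave relative to a Gaussian. The cavity method expresses that law through a vector Parisi diffusion. We show that its tails violate log-concavity unless, after an initial time, any two coordinates either move identically or have uncorrelated noise.

The cavity step follows Aizenman–Sims–Starr [1] and Panchenko [15, 18]. The diffusion for $d=2$ is that of [11], and branching diffusions describe spins in Auffinger–Jagannath [5]. Large exponential tilts of cavity fields are also used in [2] to separate overlap levels. The fixed point (3) comes from Chen [9, 10].

## 2. Preliminaries

Put $\theta_{ab}(x)=x\xi_{ab}'(x)-\xi_{ab}(x)$. For a matrix $Q$ write $\xi'(Q)=(\xi'_{ab}(Q_{ab}))_{a,b}$ and $\Theta(Q)=\sum_{a,b}\theta_{ab}(Q_{ab})$. By the Schur product theorem, both maps are nondecreasing on positive semidefinite matrices. Cauchy–Schwarz gives, for $x,y\in[0,1]$ and $k=1,2$,
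$$\xi_{ab}^{(k)}(q)^2\le\xi_{aa}^{(k)}(x)\,\xi_{bb}^{(k)}(y)\quad\text{if }q^2\le xy.\tag{1}$$
The inequality is strict when $k=1$ and $q^2<xy$.

### 2.1 The Parisi formula

For a probability measure $\nu$ on $[0,1]$, let $\Phi_{a,\nu}$ solve
$$\partial_s\Phi=-\tfrac12\xi_{aa}''(s)\big(\Phi_{xx}+\nu[0,s]\Phi_x^2\big),\qquad\Phi(1,x)=\log2\cosh x.$$
Set $\mathcal P_a(\nu)=\Phi_{a,\nu}(0,h_a)-\frac12\big(\theta_{aa}(1)-\int\theta_{aa}\,d\nu\big)$. For every mixture, $N^{-1}\mathbb E\log Z_N^a\to\min\mathcal P_a$ [16], and the minimizer $\mu_a$ is unique [4]. Write $F_*=\sum_a\mathcal P_a(\mu_a)$.

The function $\phi_a=\partial_x\Phi_{a,\mu_a}(\eta_a,\cdot)$ is odd and bounded, with bounded first two derivatives and $\phi_a'>0$. For $z_a\sim N(0,\xi_{aa}'(\eta_a))$,
$$\mathbb E\phi_a(h_a+z_a)^2=\eta_a,\qquad\xi_{aa}''(\eta_a)\,\mathbb E\phi_a'(h_a+z_a)^2\le1.\tag{2}$$
See [3, 4] and [11, Proposition 1].

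For $|q|\le\sqrt{\eta_a\eta_b}$, take $(z_a,z_b)$ jointly Gaussian with these marginals and covariance $\xi'_{ab}(q)$. Define $q^*_{ab}$ as the solution in this interval of
$$q=f(q):=\mathbb E\,\phi_a(h_a+z_a)\phi_b(h_b+z_b).\tag{3}$$
By (2), $f$ maps the interval into itself. In its interior, $f'(q)=\xi_{ab}''(q)\mathbb E\phi_a'\phi_b'$ and the Gaussian pair is nondegenerate. Since $\phi_a'$ is not constant, Cauchy–Schwarz is strict, so (1) and (2) give $|f'|<1$. Thus the solution exists and is unique. It equals $\eta$ for identical systems by (2), and it is zero when $h_ah_b=0$ by oddness.

### 2.2 The vector Parisi diffusion

Let $C$ be a nondecreasing Lipschitz path of symmetric $d\times d$ matrices on $[0,1]$, with $C(0)=0$. Let $W$ be the centered Gaussian process with independent increments and $\operatorname{Cov}W_s=C(s)$. Let $\zeta$ be a probability measure on $[0,1]$ and put $\alpha(s)=\zeta[0,s]$.

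For finitely supported $\zeta$, define $\Psi(1,x)=\sum_a\log2\cosh x_a$ and
$$\Psi(s,x)=\tfrac1m\log\mathbb E\,e^{m\Psi(t,x+W_t-W_s)}\quad\text{if }\alpha=m\text{ on }[s,t),\tag{4}$$
with a plain expectation when $m=0$. Let $\mathbb P_{s,x}$ be the law of the solution of
$$dX_r=\alpha(r)\dot C(r)\nabla\Psi(r,X_r)\,dr+dW_r,\qquad X_s=x.$$
Given $X$, let $\epsilon\in\{\pm1\}^d$ have independent coordinates with means $\tanh X_1^a$.

By Girsanov's theorem, the transition over an interval in (4) is the Gaussian one tilted by $e^{m(\Psi(t,X_t)-\Psi(s,x))}$. Differentiating (4) inductively gives
$$\nabla\Psi(s,x)=\mathbb E_{s,x}\epsilon,\qquad0\preceq\nabla^2\Psi(s,x)\preceq\operatorname{Cov}_{s,x}(\epsilon)\preceq dI.$$
Also $\partial_s\Psi=-\frac12(\operatorname{tr}(\dot C\nabla^2\Psi)+\alpha\nabla\Psi^{T}\dot C\nabla\Psi)$. Subtracting two such equations and using the maximum principle gives $\|\Psi-\tilde\Psi\|_\infty\le K\int|\alpha-\tilde\alpha|$.

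We therefore define $\Psi$ for general $\zeta$ by approximation. The Hessian bound makes the gradients converge uniformly, and the diffusions converge by Gronwall's lemma. The following facts hold in the limit.

**(D1)** $M_r=\nabla\Psi(r,X_r)=\mathbb E[\epsilon\mid\mathcal F_r]$ is a continuous martingale with $|M^a_r|<1$. Since the drift is bounded, $1\mp\partial_a\Psi(s,x)\asymp e^{-2|x_a|}$ for $\pm x_a\ge0$, uniformly in the other variables.

**(D2)** Relative to the law of $x+W_\cdot-W_s$, the law of $X$ has density
$$\exp\Big(\Psi(1,X_1)-\int\Psi(r\vee s,X_{r\vee s})\,\zeta(dr)\Big).$$
In particular, under $\mathbb P_{0,h}$ the support of $X_s$ is $h+\operatorname{Ran}C(s)$.

**(D3)** If $\dot C$ is block diagonal on $[t,1]$, then for $r\ge t$ the function $\Psi(r,\cdot)$ is the sum of the corresponding functions for the blocks. The blocks evolve independently after time $t$.

Given an ultrametric $n\times n$ array $U$ with entries in $[0,1]$ and diagonal $1$, run $n$ copies of $X$ from $(0,h)$. Copies $l,l'$ share their noise until time $U_{ll'}$ and use independent noise afterwards. Their spins are sampled conditionally independently. Let $\Pi_U$ be the law of $(\epsilon^l,X_1^l)_{l\le n}$. It is weakly continuous in $U$, because $X$ is a continuous function of its noise.

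### 2.3 Synchronization and cascades

Let $\mathcal K$ be the countable family of functions $k(R)=\prod_{j\le m}v_j^TR^{\circ p}v_j$, where $m,p\ge1$, $v_j\in\mathbb Q^d$, and $R^{\circ p}$ is the entrywise power. We use the following results.

**(S) Synchronization** [18], together with [14] and [15, Chapter 2]. Let $(R^{ll'})_{l,l'\ge1}$ be a weakly exchangeable positive semidefinite array of $d\times d$ blocks. Suppose its diagonal blocks equal a deterministic matrix with unit diagonal. Suppose that for all $k\in\mathcal K$, $n\geq 2$ and bounded functions $f$ of $(R^{ll'})_{l,l'\le n}$,
$$\mathbb Efk(R^{1,n+1})=\frac1n\mathbb Ef\,\mathbb Ek(R^{12})+\frac1n\sum_{l=2}^n\mathbb Efk(R^{1l}).\tag{5}$$
Then $U_{ll'}=\operatorname{tr}R^{ll'}/d$ is nonnegative and ultrametric. For $l\neq l'$ we have $R^{ll'}=Q(U_{ll'})$, where $Q$ is a deterministic nondecreasing Lipschitz map into symmetric positive semidefinite matrices. Any nondecreasing finite discretization of the off-diagonal entries of $U$ is the overlap array of a Ruelle cascade.

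**(R) Cascade invariance** [6], [15, Chapters 2 and 4]. Let $\zeta$ have atoms $s_0<\dots<s_k$, and let $(w_\beta)$ be the weights of its Ruelle cascade. Let $z_\beta$ be an independent Gaussian field with covariance $C(s_j)$ between leaves of overlap $s_j$. Then
$$\mathbb E\log\sum_\beta w_\beta e^{\Psi(s_k,h+z_\beta)}=\Psi(0,h).$$
After reweighting by $e^{\Psi(s_k,h+z_\beta)}$ and relabeling the tree, the normalized weights have their original law and are independent of the fields. The fields form a tree-indexed Markov chain with the tilted transitions of (4). The same holds for any Lipschitz terminal function in (4).

## 3. Log-concavity of local fields

For $\Sigma\succ0$, let $\mathrm{LC}(\Sigma)$ be the class of finite measures on $\mathbb R^n$ with density $\exp(-\frac12y^T\Sigma^{-1}y-V(y))$, where $V$ is convex with values in $(-\infty,\infty]$. We use three classical facts.

- By Prékopa's theorem on marginals of log-concave functions, a surjective affine map with linear part $A$ sends $\mathrm{LC}(I)$ into $\mathrm{LC}(AA^T)$.
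- Under a probability measure in $\mathrm{LC}(I)$, a $1$-Lipschitz function deviates from its mean by more than $t$ with probability at most $2e^{-t^2/2}$ [13].
- If $\kappa_j\in\mathrm{LC}(\Sigma_j)$, $\Sigma_j\to\Sigma\succ0$, and $\kappa_j$ converges weakly to an absolutely continuous $\kappa$, then $\kappa\in\mathrm{LC}(\Sigma)$. This follows from Borell's closure and characterization theorems [7], applied to $e^{y^T\Sigma_j^{-1}y/2}\kappa_j(dy)$ times a compactly supported continuous log-concave cutoff.

Call a sequence of events *exponentially rare* if its disorder-averaged probability is at most $Ke^{-N/K}$ for some $K$.

Consider a single model, with local fields
$$\ell_i(\sigma)=\tfrac12\sigma_i\big(H_N(\sigma)-H_N(\sigma^{\oplus i})\big),$$
where $\sigma^{\oplus i}$ has spin $i$ flipped. Fix $e\in\{\pm1\}^n$. For $\underline\sigma=(\sigma^1,\dots,\sigma^n)$ sampled under $\mathbb EG_N^{\otimes n}$, put
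$$\hat\kappa=\frac1N\sum_{i:\,(\sigma_i^l)_l=e}\delta_{(\ell_i(\sigma^l))_{l\le n}},\qquad\kappa_{\underline\sigma}=\mathbb E[\hat\kappa\mid\underline\sigma].$$

**Lemma 4.** For bounded Lipschitz $f$ and $\delta>0$, the event $|\hat\kappa(f)-\kappa_{\underline\sigma}(f)|>\delta$ is exponentially rare. Moreover, there is a matrix $\Sigma=(\xi'(R(\sigma^l,\sigma^{l'})))_{l,l'}+O(1/N)$ such that $\kappa_{\underline\sigma}\in\mathrm{LC}(\Sigma)$ whenever $\Sigma\succ0$.

*Proof.* Write $H_N$ as an affine function of a finite-dimensional standard Gaussian vector $g$. Given $\underline\sigma$, the density of $g$ is proportional to
$$\exp\Big(-\tfrac12|g|^2+\sum_lH_N(\sigma^l)-n\log Z_N\Big).$$
This law belongs to $\mathrm{LC}(I)$, since $\log Z_N$ is convex in $g$.

Under the original Gaussian law, Taylor's formula gives
$$\operatorname{Cov}(\ell_i(\sigma),\ell_i(\sigma'))=\xi'(R(\sigma,\sigma'))+O(1/N),\qquad\operatorname{Cov}(\ell_i(\sigma),\ell_j(\sigma))=O(1/N)\quad(i\ne j).$$
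So the linear part of $g\mapsto(\ell_i(\sigma))_{i\le N}$ has bounded operator norm. Hence $\hat\kappa(f)$ is $O(N^{-1/2})$-Lipschitz in $g$, uniformly in $\underline\sigma$. This proves the first claim.

Permuting the sites with pattern $e$ fixes $\underline\sigma$ and preserves the law of $H_N$. All these sites therefore have the same conditional law of $(\ell_i(\sigma^l))_l$. The measure $\kappa_{\underline\sigma}$ is a multiple of that law, which is an affine image of a law in $\mathrm{LC}(I)$. ∎

## 4. Overlaps with no exponential cost

For $\boldsymbol\sigma=(\sigma^1,\dots,\sigma^d)$ let $R(\boldsymbol\sigma,\boldsymbol\sigma')=(R(\sigma^a,\sigma'^b))_{a,b}$. Let $\mathbf G_N=\bigotimes_aG_N^a$.

Call a matrix $D$ *accessible* if there is no $\delta>0$ for which $\{|R(\boldsymbol\sigma,\boldsymbol\sigma)-D|<\delta\}$ is exponentially rare under $\mathbf G_N$. Here $|\cdot|$ is the Frobenius norm. The accessible matrices form a compact set. By a finite covering, any compact set containing none of them is exponentially rare. So it suffices to describe the accessible matrices.

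**Proposition 5.** Let $D$ be accessible. There are a probability measure $\zeta$ with support $S\subset[0,1)$ and a nondecreasing Lipschitz path $Q$ of symmetric matrices on $S\cup\{0,1\}$, with $Q(0)=0$ and $Q(1)=D$, such that the following holds. Define $C=\xi'(Q)$ on $S\cup\{0,1\}$, extend it affinely across the complementary intervals, and start $X$ at $(0,h)$.

**(a)** $D=\mathbb E\epsilon\epsilon^T$, and $Q(s)=\mathbb EM_sM_s^T$ for $s\in S$.

**(b)** $\Psi(0,h)-\frac12\big(\Theta(D)-\int\Theta(Q)\,d\zeta\big)\le F_*$.

**(c)** For $s\in S$, $x\in h+\operatorname{Ran}C(s)$, $a\le d$ and $e=\pm1$, the function
$$\lambda\mapsto\log\mathbb E_{s,x}\big[e^{\lambda X_1^a}1_{\{\epsilon^a=e\}}\big]-\tfrac12\lambda^2\big(C_{aa}(1)-C_{aa}(s)\big)$$
is concave on $\mathbb R$.

**(d)** For $s\in S$ and $\delta>0$, the event $\{|R(\boldsymbol\sigma,\boldsymbol\sigma)-D|+|R(\boldsymbol\sigma,\boldsymbol\sigma')-Q(s)|<\delta\}$ is not exponentially rare under $\mathbf G_N^{\otimes2}$.

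*Proof.* **Step 1: a penalized system.** Enumerate $\mathcal K$ and rescale its members to functions $k_j$ with $C^1$ norm at most $4^{-j}$ on $[-1,1]^{d\times d}$. Let $Y_{N,j}$ be independent centered Gaussian fields with covariances $k_j(R(\boldsymbol\sigma,\boldsymbol\sigma'))$. For $u\in[1,2]^{\mathbb N}$, put $Y_N=N^{3/8}\sum_ju_jY_{N,j}$ and
$$\mathcal H_N(\boldsymbol\sigma)=\sum_aH_N^a(\sigma^a)-N|R(\boldsymbol\sigma,\boldsymbol\sigma)-D|^2+Y_N(\boldsymbol\sigma).$$
Let $\mathcal G_N$ be its Gibbs measure and $F_N(u)=\mathbb E\log\sum e^{\mathcal H_N}$. Uniformly in $u$, $\mathbb E\max|Y_N|=O(N^{7/8})$.

Let $V_N\le1$ be the $\mathbf G_N$-average of $e^{-N|R(\boldsymbol\sigma,\boldsymbol\sigma)-D|^2}$. Accessibility gives $\limsup N^{-1}\log\mathbb EV_N=0$. The function $\log V_N$ is $O(\sqrt N)$-Lipschitz in the Gaussian disorder. So $\mathbb E\log V_N\le-2\delta N$ implies $\mathbb EV_N\le e^{-\delta N}+e^{-c\delta^2N}$. It follows that $\limsup N^{-1}\mathbb E\log V_N=0$.

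Thus $F_N(u)\le NF_*+o(N)$, with equality along a subsequence. Call a sequence of sizes *good* if equality holds along it. This does not depend on $u$. Along a good sequence,
$$\frac{\mathcal G_N(\boldsymbol\sigma)}{\mathbf G_N(\boldsymbol\sigma)}\le e^{\Lambda_N-N|R(\boldsymbol\sigma,\boldsymbol\sigma)-D|^2},\qquad\Lambda_N\ge0,\quad\mathbb E\Lambda_N=o(N),\tag{6}$$
where $\Lambda_N=2\max|Y_N|-\log V_N$. Therefore $R(\boldsymbol\sigma,\boldsymbol\sigma)\to D$ under $\mathbb E\mathcal G_N$, and we obtain the transfer principle:

**(T)** Along a good sequence, an event that is exponentially rare under $\mathbf G_N^{\otimes n}$ has probability tending to zero under $\mathbb E\mathcal G_N^{\otimes n}$. The event may depend on the original disorder.

**Step 2: adding two sites.** Define $\mathcal H'_N$ as $\mathcal H_N$, with $N^{-(p-1)/2}$ replaced by $(N+2)^{-(p-1)/2}$. Denote its Gibbs measure and average by $\mathcal G_N'$ and $\langle\cdot\rangle'$. In law, $\mathcal H_N=\mathcal H_N'+y$. Up to the errors listed below,
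$$\mathcal H_{N+2}(\boldsymbol\sigma,\epsilon_1,\epsilon_2)=\mathcal H'_N(\boldsymbol\sigma)+\sum_{j=1}^2\epsilon_j\cdot(h+z_j(\boldsymbol\sigma)).\tag{7}$$
Here $y,z_1,z_2$ are independent centered Gaussian fields, independent of $\mathcal H'_N$. The covariance of $y$ is $2\Theta(R)+O(1/N)$, and that of each $z_j$ is $\xi'(R)+O(1/N)$. The errors in (7) are:

1. the monomials with at least two indices at the new sites, which form an independent Gaussian field of variance $O(1/N)$;
2. the change in the penalty, which is $O(|R(\boldsymbol\sigma,\boldsymbol\sigma)-D|+1/N)$;
3. the replacement of $Y_{N+2}$ by $Y_N$, which changes covariances by $O(N^{-1/4})$.

Jensen's inequality and Gaussian interpolation show that $F_{N+2}(u)-F_N(u)$ is bounded uniformly in $N,u$. Since $\mathbb E\max|y|=O(\sqrt N)$, (6) also gives $R(\boldsymbol\sigma,\boldsymbol\sigma)\to D$ under $\mathbb E\mathcal G_N'$ along good sequences, uniformly in $u$.

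**Step 3: choice of $N$ and $u$.** Take the $u_j$ independent and uniform on $[1,2]$. Let $N_k$ be a good sequence, and choose integers $L_k$ with $L_k/N_k\to0$ slowly enough. By Step 1,
$$\mathbb E_u(F_{N_k+2L_k}-F_{N_k})\le L_k(2F_*+o(1)).$$
So some $N\in[N_k,N_k+2L_k)$ satisfies
$$\mathbb E_u(F_{N+2}-F_N)\le2F_*+o(1).\tag{8}$$
These sizes $N$, and the sizes $N+2$, are good because the increments are bounded. From now on we use only these sizes.

The logarithm of the partition function of $\mathcal H_N'$ has fluctuations $O(\sqrt N)$. The standard perturbation estimate [15, §3.2] therefore gives, for each $j$,
$$\mathbb E_u\mathbb E\big\langle|Y_{N,j}-\mathbb E\langle Y_{N,j}\rangle'|\big\rangle'=o(N^{3/8}).$$
Gaussian integration by parts yields (5) for $\mathcal G'_N$, with an error whose absolute value tends to zero on average over $u$. The self-overlap terms cancel in the limit because $R(\boldsymbol\sigma,\boldsymbol\sigma)\to D$.

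Form a summable weighted sum of these absolute errors over $j$, $n$ and monomials $f$. It is $o(1)$ on a set of $u$ of probability $1-o(1)$. By (8) and boundedness, that set contains some $u=u_N$ with $F_{N+2}(u)-F_N(u)\le2F_*+o(1)$. Fix this choice.

Pass to a subsequence along which the overlap array of $\mathcal G_N'$ converges, and apply (S). Let $\zeta$ be the law of $U_{12}$ and $S$ its support. Positivity of the two-replica Gram matrix gives $Q(s)\preceq D$ on $S$. Since $\operatorname{tr}Q(s)=d\,s$, setting $Q(0)=0$ and $Q(1)=D$ is consistent and keeps $Q$ nondecreasing and Lipschitz.

**Step 4: the cavity limit.** For $n$ replicas from $\mathcal G_{N+2}$, let $\omega_i$ be the collection of all their spins and local fields at site $i$. The local fields are those of the original Hamiltonians $H^a_{N+2}$.

We claim that the overlaps and $(\omega_{N+1},\omega_{N+2})$ converge jointly in law to $(Q(U_{ll'}))_{l,l'}$ and two conditionally independent samples from $\Pi_U$. We also claim that
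$$F_{N+2}-F_N\to2\Psi(0,h)-\Big(\Theta(D)-\int\Theta(Q)\,d\zeta\Big).\tag{9}$$

Test the first claim against bounded Lipschitz functions. Error 3 is removed by Gaussian interpolation, conditionally on the other disorder. Errors 1 and 2 tend to zero in every $L^p(\mathbb E\mathcal G_N')$, and the normalized cavity weights have bounded moments by Jensen's inequality. So these errors can be removed too. Likewise, the local fields at the new sites can be replaced by $h+z_j$.

Put $w=\prod_{j,a}2\cosh(h_a+z_j^a)\ge1$. We are left with $\mathbb E\log\langle w\rangle'$, $\mathbb E\log\langle e^y\rangle'$, and expressions
$$\mathbb E\,\frac{\langle f\prod_{l\le n}w(\boldsymbol\sigma^l)\rangle'}{(\langle w\rangle')^n},$$
where $f$ is a bounded continuous function of the overlaps and the fields. Truncate the fields, and approximate $\log x$ and $x^{-n}$ by polynomials. Each quantity is then approximated by the expectation of a continuous function of finitely many overlaps and covariances. The error is uniform over the underlying random measure, as in [15, Theorem 1.3].

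Hence the limits can be computed on the cascades that discretize $U$, with atoms $s_0<\dots<s_k$ in $S$. To match the diagonal, add to each $z_j$ a Gaussian vector of covariance $C(1)-C(s_k)$, integrated as part of the Gibbs average, and treat $y$ in the same way.

For these cascades both claims are (R). Indeed, the terminal function $\log w$ is a sum over the two sites, so their tilted chains are independent. For $y$ the terminal function is linear, and (4) gives $\Theta(D)-\int\Theta(Q)\,d\zeta$. Refining the discretization and using the continuity in §2.2 proves the claims. Now (9) gives (b), and (T) gives (d).

Let $\hat\Pi_N$ be the empirical measure of the $\omega_i$. The sites are exchangeable, so $\hat\Pi_N$ is tight. Any joint limit $(U,\hat\Pi)$ satisfies $\mathbb E[\hat\Pi\mid U]=\Pi_U$ and $\mathbb E[\hat\Pi^{\otimes2}\mid U]=\Pi_U^{\otimes2}$. Thus, jointly with the overlaps,
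$$\hat\Pi_N\Rightarrow\Pi_U.\tag{10}$$
Overlaps are integrals of spin products against $\hat\Pi_N$. This gives $D=\mathbb E\epsilon\epsilon^T$ and $Q(s)=\mathbb EM_sM_s^T$ for $\zeta$-almost every $s$, hence on $S$ by continuity. This is (a). Since $|M^a_s|<1$, we have $Q_{aa}(s)<1$ on $S$, so $1\notin S$.

**Step 5: proof of (c).** Fix $s\in S$ and $a$. Put $c=C_{aa}(s)$ and $v=C_{aa}(1)-c>0$. Let $U^*$ be the $n\times n$ array with all off-diagonal entries equal to $s$. It lies in the support of the law of $(U_{ll'})_{l,l'\le n}$. Indeed, in a finite cascade, $n$ samples have all their mutual overlaps equal to a given atom with positive probability.

By (10), (T) and Lemma 4, we can choose realizations along a subsequence for which

- the overlaps tend to $Q(U^*)$ and $\hat\Pi_N\to\Pi_{U^*}$;
- for system $a$, $\hat\kappa-\kappa_{\underline\sigma}\to0$ on a countable convergence-determining family of test functions.

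Write $(e_l,y_l)$ for the spin and terminal field of coordinate $a$ in copy $l$ under $\Pi_{U^*}$. Given $X_s$, these pairs are independent with law $\pi_{X_s}$, where $\pi_x$ is the law of $(\epsilon^a,X_1^a)$ under $\mathbb P_{s,x}$. By (D2), the vector $(y_l)$ is absolutely continuous. By the closure property in §3, its law restricted to any given spin pattern lies in $\mathrm{LC}(\Sigma)$, where $\Sigma=vI+c\mathbf 1\mathbf 1^T$.

Condition on $(e_l,y_l)_{2\le l\le n}$. The conditional law of $y_1$, restricted to $e_1=e$, lies in $\mathrm{LC}(v_n)$, where
$$\frac1{v_n}=(\Sigma^{-1})_{11}=\frac1v\Big(1-\frac c{v+nc}\Big)\to\frac1v.$$
By martingale convergence and the law of large numbers, the conditional law of $(e_1,y_1)$ converges almost surely to $\pi_{X_s}$ as $n\to\infty$. Therefore $\pi_x(e,\cdot)\in\mathrm{LC}(v)$ for almost every value $x$ of $X_s$. By continuity in $x$, this holds on the whole support $h+\operatorname{Ran}C(s)$.

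Finally, if this density is $e^{-y^2/2v-V(y)}$, the function in (c) equals $\log\int e^{-(y-v\lambda)^2/2v-V(y)}dy$. It is concave by Prékopa's theorem. ∎

## 5. Rigidity

Fix an accessible $D$ and the objects of Proposition 5. Put $s_0=\min S$. By (a), $|D_{ab}|<1$ for $a\ne b$.

Write $a\sim_sb$ if $W_s^b=\iota W_s^a$ almost surely for a fixed sign $\iota$. Equivalently, $C(s)(\mathbf e_a-\iota\mathbf e_b)=0$. This is an equivalence relation. For $a\ne b$ it holds exactly on a closed interval $[0,t_{ab}]$, and $t_{ab}<1$ by (1).

**Lemma 6.** Let $a\ne b$ and $s\in S$, and suppose $C_{ab}(s)^2=C_{aa}(s)C_{bb}(s)>0$. Then for some sign $\iota$,
$$W^b_s=\iota W_s^a,\qquad M_s^b=\iota M_s^a,$$
and the centered parts of $H_N^b(\sigma)$ and $H_N^a(\iota\sigma)$ coincide.

*Proof.* We have $W_s^b=\kappa W_s^a$ with $\kappa\ne0$. By (1), $Q_{ab}(s)^2=Q_{aa}(s)Q_{bb}(s)>0$. So (a) gives $M_s^b=\kappa'M_s^a$ with $\kappa'\ne0$. Thus on $h+\operatorname{Ran}C(s)$,
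$$\partial_b\Psi(s,x)=\kappa'\partial_a\Psi(s,x),\qquad x_b-h_b=\kappa(x_a-h_a).$$
Let $x_a\to\infty$ and use (D1). The limits give $\kappa'=\operatorname{sgn}\kappa=:\iota$, and the rates of convergence give $|\kappa|=1$.

Hence $Q_{aa}(s)=Q_{bb}(s)=\iota Q_{ab}(s)=:q>0$, and
$$0=\operatorname{Var}(W_s^a-\iota W_s^b)=\sum_ppq^{p-1}\big(B_{p,aa}+B_{p,bb}-2\iota^pB_{p,ab}\big).$$
Each bracket is $\operatorname{Var}(g^b_{i_1\dots i_p}-\iota^pg^a_{i_1\dots i_p})$, so each vanishes. ∎

**Proposition 7.** For $a\ne b$, the function $C_{ab}$ is constant on $[t_{ab}\vee s_0,1]$.

### 5.1 A formula for the Laplace transform

Reversing the sign of a coordinate of $X,W,h,\epsilon$, and conjugating $C$ accordingly, preserves §2.2 and property (c). We will use such reversals freely. The constants $K$ below are uniform over them.

Let $\bar\Psi(r,x)=\mathbf 1\cdot x+\frac12\int_r^1\alpha\,\mathbf 1^T\dot C\mathbf 1$ be the solution with terminal function $\mathbf 1\cdot x$. Let $\bar{\mathbb P}_{s,x}$ be the law of the corresponding Gaussian process, $dX=\alpha\dot C\mathbf 1\,dr+dW$. Put $\rho=\Psi-\bar\Psi$. Then $\rho(1,x)=\sum_jL(x_j)$, where $L(y)=\log(1+e^{-2y})$. Dividing the two densities (D2) gives
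$$\frac{d\mathbb P_{s,x}}{d\bar{\mathbb P}_{s,x}}=\exp\Big(\rho(1,X_1)-\int\rho(r\vee s,X_{r\vee s})\,\zeta(dr)\Big).\tag{11}$$

For finitely supported $\zeta$, (4) becomes $\rho(s,x)=m^{-1}\log\bar{\mathbb E}_{s,x}e^{m\rho(t,X_t)}$ with $m\in[0,1]$. Jensen's inequality and passage to the limit give
$$\bar{\mathbb E}_{r,x}\rho(1,X_1)\le\rho(r,x)\le\log\bar{\mathbb E}_{r,x}\prod_j(1+e^{-2X_1^j}).\tag{12}$$
Define $u_j(r,x)=\bar{\mathbb E}_{r,x}e^{-2X_1^j}=k_j(r)e^{-2x_j}$, where $1/K\le k_j\le K$. Let $w(x)=\sum_je^{-2x_j}$. Expanding both sides of (12) yields, for all $r,x$,
$$0\le\rho(r,x)\le\sum_j\log(1+Ke^{-2x_j}),\qquad\Big|\rho(r,x)-\sum_ju_j(r,x)\Big|\le Kw(x)^2.\tag{13}$$
For $w(x)\geq1$, the second bound follows from the first.

Fix $s\in S$, $x\in h+\operatorname{Ran}C(s)$ and $a$. Put $c(r)=C(r\vee s)-C(s)$. Under $\bar{\mathbb P}_{s,x}$, tilting by $e^{\lambda X_1^a}$ shifts the path by $\lambda c(r)\mathbf e_a$. Also $\mathbb P(\epsilon^a=1\mid X)=e^{-L(X_1^a)}$. By (11), the function in (c) with $e=1$ differs by a linear function from $\log J(\lambda)$, where
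$$J(\lambda)=\bar{\mathbb E}_{s,x}\exp\Big(\sum_{j\ne a}L\big(X_1^j+\lambda c_{aj}(1)\big)-\int\rho\big(r\vee s,X_{r\vee s}+\lambda c(r)\mathbf e_a\big)\zeta(dr)\Big).\tag{14}$$
Thus **$\log J$ is concave**.

Each $u_j(r,X_r)$ is a $\bar{\mathbb P}$-martingale. So for fixed $s,\lambda$, as $w(x)\to0$, (13) gives
$$\log J(\lambda)=\sum_{j\ne a}u_j(s,x)e^{-2\lambda c_{aj}(1)}-\sum_ju_j(s,x)\int e^{-2\lambda c_{aj}(r)}\zeta(dr)+O(w(x)^2).\tag{15}$$

### 5.2 Proof of Proposition 7

Let $t^*_{ab}$ be the smallest $r$ such that $C_{ab}$ is constant on $[r,1]$. Call a pair $a\neq b$ *bad* if $t^*_{ab}>t_{ab}\vee s_0$. Suppose there is a bad pair, and let $t$ be the largest $t^*_{ab}$ over bad pairs. Then $t>s_0$, so $m:=\zeta[0,t)>0$. The choice of $t$ has three consequences.

- **(i)** If $i\not\sim_tj$, then $C_{ij}$ is constant on $[t,1]$.
- **(ii)** If $i\sim_tj$ and $i\ne j$, then $C_{ij}$ is constant on $[t_{ij},1]$.
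- **(iii)** For some $i\not\sim_tj$, the function $C_{ij}$ is nonconstant on $[r,t]$ for every $r<t$.

Below, "class" means class of $\sim_t$.

**Case 1: $S$ accumulates at $t$ from the left.**

The coordinates with $C_{jj}(t)=0$, if any, form one class. By (i), they are uncorrelated with all other coordinates at all times. By (D3) we may delete them. Then for $s<t$ close to $t$, all $C_{jj}(s)$ are positive and $\sim_s$ equals $\sim_t$.

Let $\gamma(r)=\max_{i\not\sim_tj}|C_{ij}(r)-C_{ij}(t)|$. This function is continuous, is convex across each gap of $S$, and vanishes at $t$. Maximize it over $[s',t]$ for $s'\in S$ increasing to $t$. By (iii), we obtain points $s\in S$, $s<t$, arbitrarily close to $t$, with
$$\gamma(s)=\max_{[s,t]}\gamma>0.$$
Fix such an $s$. Let $a\not\sim_tb$ attain $\gamma(s)$, and let $I$ be the class of $b$.

By Lemma 6, for $j\notin I$ the linear form $v\mapsto v_j$ on $\operatorname{Ran}C(s)$ is not a multiple of $v\mapsto v_b$. So a generic vector of this range with $v_b=0$ has $v_j\ne0$ for all $j\notin I$. Perturb it slightly and reverse signs of coordinates. We obtain $v\in\operatorname{Ran}C(s)$ with
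$$v_j=v_b>0\quad(j\in I),\qquad v_j>v_b\quad(j\notin I).$$

Take $x=h+Tv$ in (15), multiply by $e^{2Tv_b}$, and let $T\to\infty$. Since $a\notin I$, the limit is
$$\sum_{j\in I}u_j(s,h)\Big(e^{-2\lambda c_{aj}(1)}-\int e^{-2\lambda c_{aj}(r)}\zeta(dr)\Big).$$
It is concave in $\lambda$. Its second derivative at zero gives
$$\sum_{j\in I}u_j(s,h)\Big(c_{aj}(1)^2-\int c_{aj}^2\,d\zeta\Big)\le0.\tag{16}$$

For $j\in I$, the function $c_{aj}$ vanishes on $[0,s]$, equals $c_{aj}(1)$ on $[t,1]$, and has absolute value at most $2\gamma(s)$ on $(s,t)$. So the bracket in (16) is at least $m\,c_{aj}(1)^2-4\gamma(s)^2\zeta((s,t))$. Moreover $|c_{ab}(1)|=\gamma(s)$, and the weights $u_j(s,h)$ are bounded above and below independently of $s$. Hence
$$m\le K\zeta((s,t)).$$
The right side tends to zero as $s\uparrow t$, a contradiction.

**Case 2: $s:=\sup(S\cap[0,t))<t$.**

Here $s\in S$, $\zeta[0,s]=m$, and $C$ is affine on $[s,t]$. Put $\Delta=C(t)-C(s)$. By (iii), choose $a\not\sim_tb$ with $\Delta_{ab}\ne0$, labeled so that $\Delta_{aa}\ge\Delta_{bb}$. Reverse signs so that $\Delta_{aj}\ge0$ for all $j$. Then $0<\Delta_{ab}\le\Delta_{aa}$.

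Let $A$ be the class of $a$. For $j\in A\setminus\{a\}$ we have $W^j=W^a$ on $[0,t_{aj}]$; the sign is positive because $\Delta_{aj}\ge0$ and $\Delta_{aa}>0$. By (ii), $c_{aj}(r)=c_{aa}(r\wedge t_{aj})$. Thus
$$c_{aj}(r)\ge\Delta_{aa}\qquad(j\in A,\ r\ge t).\tag{17}$$

By (i) and (D3), $\rho(r,\cdot)=\sum_I\rho_I(r,\cdot)$ for $r\ge t$, where the sum is over classes. Each $\rho_I$ satisfies (11)–(13) in its own coordinates. In particular, since (11) has total mass one,
$$\bar{\mathbb E}_{t,y}\exp\Big(\rho_I(1,X_1)-\int_{[t,1]}\rho_I(r,X_r)\,\zeta(dr)\Big)=e^{m\rho_I(t,y)}.$$
For $I\ne A$, the shift in (14) is constant on $[t,1]$. We can therefore integrate out these classes after time $t$. For any $x\in h+\operatorname{Ran}C(s)$ this gives
$$J(\lambda)=e^{-m\rho(s,x)}\,\bar{\mathbb E}_{s,x}\big[\Omega\,e^{\Gamma_\lambda}\big].$$
Here $\Omega$ is the product of $e^{m\rho_I(t,X_t)}$ over the classes on which $\Delta\mathbf e_a$ vanishes. Writing $\sum'$ for the sum over the remaining classes $I\ne A$,
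$$\Gamma_\lambda=m{\sum_I}'\rho_I(t,X_t+\lambda\Delta\mathbf e_a)+\sum_{j\in A\setminus\{a\}}L\big(X_1^j+\lambda c_{aj}(1)\big)-\int_{[t,1]}\rho_A\big(r,X_r+\lambda c(r)\mathbf e_a\big)\zeta(dr).$$
The class of $b$ occurs in $\sum'$.

The entries $\Delta_{aj}$ are constant on each class. So (13), (17) and dominated convergence give $\bar{\mathbb E}[\Omega e^{\Gamma_\lambda}]\to\bar{\mathbb E}\Omega$ as $\lambda\to+\infty$. A concave function with a finite limit at $+\infty$ lies below that limit. Hence $\bar{\mathbb E}[\Omega e^{\Gamma_\lambda}]\le\bar{\mathbb E}\Omega$, and therefore $\bar{\mathbb E}[\Omega\Gamma_\lambda]\le0$.

Among the nonnegative terms of $\Gamma_\lambda$ keep only that of the class of $b$, and bound it below by (12). Bound the negative term by (13) and (17). For $\lambda\ge0$ we obtain
$$m\,\bar{\mathbb E}\big[\Omega\,L(X_1^b+\lambda\Delta_{ab})\big]\le Ke^{-2\lambda\Delta_{aa}}\sum_{j\in A}\bar{\mathbb E}\big[\Omega e^{-2X_t^j}\big].$$
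Multiply by $e^{2\lambda\Delta_{ab}}$ and let $\lambda\to\infty$. By Fatou's lemma, the lower limit on the left is at least $mk_b(t)\bar{\mathbb E}[\Omega e^{-2X_t^b}]>0$. This forces $\Delta_{ab}=\Delta_{aa}$, and then
$$m\,\bar{\mathbb E}\big[\Omega e^{-2X_t^b}\big]\le K\sum_{j\in A}\bar{\mathbb E}\big[\Omega e^{-2X_t^j}\big],\tag{18}$$
with $K$ independent of $x$.

Since $\Delta\succeq0$ and $\Delta_{bb}\le\Delta_{aa}=\Delta_{ab}$, we have $\Delta(\mathbf e_a-\mathbf e_b)=0$. So under $\bar{\mathbb P}_{s,x}$ the increments $X_t^j-x_j$, $j\in A\cup\{b\}$, all coincide. Cancelling the common expectation in (18) gives
$$me^{-2x_b}\le K\sum_{j\in A}e^{-2x_j}\qquad\text{for all }x\in h+\operatorname{Ran}C(s).$$
On this affine space, $x_j-x_a$ is constant for $j\in A$. Thus $x_a-x_b$ is bounded above there, and hence constant. This means $C(s)(\mathbf e_a-\mathbf e_b)=0$. Adding $\Delta$ gives $a\sim_tb$, a contradiction. ∎

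## 6. Proofs of the theorems

For $a\neq b$ put $\tau_{ab}=t_{ab}\vee s_0$.

**Lemma 8.** We have $\tau_{ab}\in S$, and $Q_{ab}(r)=D_{ab}$ for all $r\in S$ with $r\ge\tau_{ab}$. If $\tau_{ab}>s_0$, then $M^b=\iota M^a$ on $[0,\tau_{ab}]$ for some sign $\iota$.

*Proof.* Since $C$ is affine on gaps and $t_{ab}<1$, we have $t_{ab}\in S\cup\{0\}$. So $\tau_{ab}\in S$.

Let $r>\tau_{ab}$. By Proposition 7 and (D3), the classes of $\sim_r$ evolve independently after time $r$. The indices $a,b$ lie in different classes, so $D_{ab}=\mathbb E\epsilon^a\epsilon^b=\mathbb EM_r^aM_r^b$. By continuity this also holds at $r=\tau_{ab}$. Now apply (a).

Suppose $\tau:=\tau_{ab}>s_0$. If $C_{aa}(\tau)>0$, Lemma 6 gives $M^b_\tau=\iota M^a_\tau$. Otherwise $Q_{aa}(\tau)=Q_{bb}(\tau)=0$, and both martingales vanish at $\tau$. Conditional expectation extends the identity to earlier times. ∎

Call the structure *decoupled* if $Q_{ab}=D_{ab}$ on $S$ for all $a\ne b$.

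**Lemma 9.** If the structure is decoupled, then $D_{ab}=q_{ab}^*$ for all $a\ne b$.

*Proof.* Let $\nu_a$ be the image of $\zeta$ under $Q_{aa}$. The increments of $C$ on $[s_0,1]$ are diagonal, so
$$\Psi(s_0,x)=\sum_a\Phi_{a,\nu_a}(Q_{aa}(s_0),x_a).$$
Indeed, for finitely supported measures on $S$ the two recursions agree, and the general case follows by approximation.

Since $\alpha=0$ on $[0,s_0)$, it follows that $\Psi(0,h)=\sum_a\Phi_{a,\nu_a}(0,h_a)$. The off-diagonal terms of $\Theta$ cancel in (b), which becomes
$$\sum_a\mathcal P_a(\nu_a)\le\sum_a\mathcal P_a(\mu_a).$$
Uniqueness of the minimizers gives $\nu_a=\mu_a$, and so $Q_{aa}(s_0)=\eta_a$. Thus $|D_{ab}|=|Q_{ab}(s_0)|\le\sqrt{\eta_a\eta_b}$. Finally $X_{s_0}=h+W_{s_0}$, so (a) at $s_0$ says exactly that $D_{ab}$ solves (3). ∎

**Lemma 10.** Let $d=2$. Either $D_{12}=q^*_{12}$, or there is a sign $\iota$ such that $H_N^2(\sigma)=H_N^1(\iota\sigma)$ and $\iota D_{12}>Q_{11}(s_0)$.

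*Proof.* By Lemma 9 we may assume the structure is not decoupled. By Lemma 8, $\tau:=\tau_{12}>s_0$, and $Q_{12}=\iota Q_{11}$ is nonconstant on $S\cap[0,\tau]$. Hence
$$\iota D_{12}=Q_{11}(\tau)>Q_{11}(s_0)\ge0.$$
Lemma 6 applies at $\tau$, with the same sign, and identifies the centered parts of the Hamiltonians. It remains to compare the fields.

By Proposition 7 and (D3), $\Psi(\tau,x)=\psi_1(x_1)+\psi_2(x_2)$ with $\psi_1,\psi_2$ even. The identity $M^2_\tau=\iota M_\tau^1$ gives $\psi_2'(h_2+\iota y)=\iota\psi_1'(h_1+y)$ for all $y$. So $\psi_2'(y)=\psi_1'(y+c)$, where $c=h_1-\iota h_2$. Both derivatives are odd, so $\psi_1'(y+c)=\psi_1'(y-c)$. Since $\psi_1'(\pm\infty)=\pm1$, it follows that $c=0$. ∎

**Proof of Theorem 1.** By Lemma 10, every accessible matrix has $D_{12}=q_{12}^*$. The compactness remark at the start of §4 gives the bound. ∎

**Proof of Theorem 2.** Take $d=2$ and $H^1=H^2=H$, so that $q^*_{12}=\eta$. The hypothesis excludes $\iota=-1$ in Lemma 10. Choose an accessible matrix with $D_{12}$ minimal. By (d), $Q_{11}(s_0)$ is also an accessible overlap of two samples from $G_N$. The second alternative of Lemma 10 would therefore contradict minimality. So the smallest accessible overlap is $\eta$. ∎

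**Proof of Theorem 3.** Take $d=3$ and three identical Hamiltonians. Call an accessible $D$ *violating* if the minimum of $|D_{12}|,|D_{13}|,|D_{23}|$ is attained only once. It suffices to show that there is no such matrix.

Let $D$ be violating. By Lemma 9, its structure is not decoupled. Since each $\sim_s$ is transitive, we can label the indices so that $\tau_{12}\ge\tau_{13}=\tau_{23}$. By Lemma 8, $\tau_{12}>s_0$ and $M^2=\pm M^1$ on $[0,\tau_{12}]$. Therefore $|D_{13}|=|D_{23}|=:x$. As $D$ is violating,
$$Q_{11}(\tau_{12})=|D_{12}|<x.$$
If $\tau_{13}>s_0$, Lemma 8 would give $x=Q_{11}(\tau_{13})\le Q_{11}(\tau_{12})$, which is false. So $\tau_{13}=\tau_{23}=s_0$. Then $Q_{13}$ and $Q_{23}$ are constant on $S$, so $Q_{12}$ is not. Hence $Q_{11}(s_0)<|D_{12}|$.

Apply (d) at $s_0$ to the three configurations $\sigma^1,\sigma'^1,\sigma^3$, which are independent samples from $G_N$. It shows that the overlaps $(Q_{11}(s_0),D_{13},D_{13})$ are accessible.

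Thus every violating matrix has absolute off-diagonal entries $(y,x,x)$ with $y<x$, and it yields another accessible matrix with absolute entries $(y',x,x)$, where $0\le y'<y$. For fixed $x$, compactness lets us choose $y$ minimal. This is a contradiction. ∎
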